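\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lambda_\ast}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Sharp blow up analysis for Keller-Segel]{Sharp blow up analysis for the Keller-Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe every blowing up sequence of local solutions to the planar parabolic-elliptic Keller-Segel system, without assuming a mass bound. Concentration excludes a diffuse part in the limit. Near a blow up point the solution is, at each time, one bubble of scale $\lambda$ up to a pointwise error of the optimal order $\lambda^2|\log\lambda|$, and $\lambda^2$ obeys a second order ODE. We deduce a sharp $\sup\times\inf$ inequality, the bubble decomposition and growth exponent at first time singularities, and the Liouville theorem for entire solutions conjectured by Chen, Li and Wang.
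\end{abstract}
\keywords{Keller-Segel system; blow up analysis; Harnack inequality; Liouville theorem.}
\subjclass[2020]{35K58, 35B44, 35B53.}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Blow up analysis}
This paper concerns sequences of positive classical solutions to the planar Keller-Segel system
\begin{equation}\label{eqn}
u_t=\Delta u-\dv(u\nabla v),\qquad -\Delta v=u .
\end{equation}
Its stationary counterpart is the Liouville equation $-\Delta v=e^v$. The blow up theory of that equation consists of the Brezis-Merle alternative \cite{BM}, the quantization of Li-Shafrir \cite{LS}, the $\sup+\inf$ inequality \cite{BLS}, and Li's pointwise comparison \cite{Li} with the bubbles
\[U_{\lambda,p}(x):=\frac{8\lambda^2}{(\lambda^2+|x-p|^2)^2}.\]

Chen, Li and Wang \cite[Theorem 1.1]{CLW} proved the parabolic quantization. They consider solutions in $Q_1=B_1\times(-1,1)$ with bounded mass and
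\begin{equation}\label{newton}
\nabla v=K*(u1_{B_1}),\qquad K(x):=-\frac{x}{2\pi|x|^2},
\end{equation}
and show that a subsequence converges to $\sum_{j=1}^{N(t)}8\pi\delta_{q_j(t)}+\rho\,dx$. They obtain the motion of the $q_j$ when $\rho$ is smooth across the atoms. They leave open whether $N(t)$ can jump and whether the solutions are close to bubbles \cite[Remarks 1.2 and 6.9]{CLW}.

We answer both questions and give parabolic forms of the other three elliptic results. We assume only that
\begin{equation}\label{H}
\sup_i\int_{-r}^{r}\Big(\int_{B_r}|\nabla v_i|\,dx\Big)^2dt<\infty\qquad\text{for every } r<1 .
\end{equation}

\begin{thm}\label{main}
Let $(u_i,v_i)$ be solutions of \eqref{eqn} in $Q_1$ satisfying \eqref{H}. Along a subsequence, $u_i(x,t)dx\rightharpoonup\mu_t$ for every $t$, and $\nabla v_i\to\nabla v$ in distributions. With $\Sigma:=\{(x,t):\mu_t(\{x\})>0\}$, the following hold.
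\begin{enumerate}
\item There is $T_\ast\in[-1,1]$ such that $\Sigma\subset\{t<T_\ast\}$ and
\[\mu_t=8\pi\sum_{(q,t)\in\Sigma}\delta_q\qquad\text{for } t\le T_\ast .\]
In $\{t>T_\ast\}$, $u_i$ converges locally uniformly to a positive function.
\item $\Sigma$ is relatively closed. It is a locally finite disjoint union of graphs of $H^1_{loc}$ curves $q:J\to B_1$ over open intervals $J$, and
\begin{equation}\label{motion}
q'(t)=\Big(\nabla v(x,t)+4\frac{x-q(t)}{|x-q(t)|^2}\Big)\Big|_{x=q(t)}\quad\text{for a.e. } t\in J.
\end{equation}
\item For each such curve there are $\lambda_i\to0$, points $x_i(t)\to q(t)$ and a positive $a\in C^2(J)$ with the following property. For every compact $J'\subset J$ there is $r>0$ such that, uniformly for $t\in J'$ and $|x-q(t)|\le r$,
\begin{equation}\label{expansion}
u_i(x,t)=(1+o(1))\,U_{\lambda_i\sqrt{a(t)},\,x_i(t)}(x)+O\big(\lambda_i^2|\log\lambda_i|\big).
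\end{equation}
\item On each compact subset of $(B_1\times J)\setminus\Sigma$ we have $u_i\geq c\lambda_i^2$, and $u_i/(\lambda_i^2|\log\lambda_i|)$ converges uniformly to a solution $w\ge0$ of $w_t=\Delta w-\nabla v\cdot\nabla w$. The function $w$ extends continuously to the curve, and
\begin{equation}\label{law}
a''(t)=-2\,w(q(t),t).
\end{equation}
In particular, $a$ is concave.
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item Condition \eqref{H} holds in the setting of \cite{CLW}. It also holds for all bounded solutions satisfying \eqref{newton}, with no uniform bound of any kind (Lemma \ref{lem:auto}).
\item Atoms cannot appear, disappear or collide inside $Q_1$, and the function $\rho$ of \cite{CLW} vanishes whenever an atom is present. Under \eqref{H} atoms may cross the lateral boundary, as $u_i=U_{\lambda_i,ct}$, $\nabla v_i=K*u_i+c$ shows.
\item If \eqref{newton} holds and no mass accumulates on $\partial B_1$, then \eqref{motion} is the system $q_j'=4\sum_{k\ne j}(q_k-q_j)/|q_k-q_j|^2$.
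\item The logarithm in \eqref{expansion} is absent from the elliptic theory. It is needed here, by the next result.
\end{enumerate}
\end{rmk}

\begin{coro}\label{harnack}
There is an absolute constant $C$ such that every bounded solution of \eqref{eqn}, \eqref{newton} in $Q_1$ satisfies
\[\sup_{B_{1/2}}u(\cdot,0)\,\cdot\inf_{B_{1/2}}u(\cdot,0)\le C\log\Big(2+\sup_{B_{1/2}}u(\cdot,0)\Big).\]
The reverse inequality holds, with another constant, along a sequence of solutions for which the supremum tends to infinity.
\end{coro}

The proof of Theorem \ref{main} has three parts. The first is a localized second moment inequality with the exact threshold $8\pi$. Symmetrization and localized moments are classical \cite{Suzuki,BCKZ}; what we add is a moving center and a shrinking radius which remove all loss. The second part uses the evolution of $\int\sqrt u$, whose link with a sharp Gagliardo-Nirenberg inequality was found by Blanchet-Carlen-Carrillo \cite{BCC}, and a variant of the stability theorem of Carlen-Figalli \cite{CF}. This gives closeness to a bubble at most times, and the free energy extends it to all times. The third part is a barrier argument.

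The closest results that we know concern a single solution of a global problem. Ohtsuka-Senba-Suzuki \cite{OSS} found the motion of an infinite time collapse in a bounded domain. Buseghin-Collot \cite{BC1} proved that every solution on $\R^2$ with mass $8\pi$ and finite second moment approaches a bubble as $t\to\infty$, at an explicit scale. The relation between $\lambda^2|\log\lambda|$ and the second moment, which underlies \eqref{law}, is visible in their formula.

\subsection{First time singularity}
We use the local setting of \cite{CLW}. Let $u$ solve \eqref{eqn}, \eqref{newton} in $Q_1^-=B_1\times(-1,0)$ with bounded mass, and be smooth on $\overline{Q_1^-}\setminus\{(0,0)\}$. Suppose $u(x,t)dx\rightharpoonup u_0dx+m\delta_0$ as $t\to0^-$, with $u_0\in L^1$ and $m>0$. By \cite[Theorem 1.4]{CLW}, $m=8\pi N$ for an integer $N$, and every sequence $r_i\to0$ has a subsequence along which
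\begin{equation}\label{tangent}
r_i^2u(r_ix,r_i^2t)\,dx\rightharpoonup8\pi\sum_{j=1}^N\delta_{\sqrt{-t}\,p_j},\qquad t<0,
\end{equation}
for some distinct points $p_j$.

\begin{thm}\label{first}
In this setting there are $\lambda_j(t)$ and $x_j(t)$ such that, as $t\to0^-$,
\[\Big\|u(t)-u_0-\sum_{j=1}^NU_{\lambda_j(t),x_j(t)}\Big\|_{L^1(B_1)}\to0 .\]
Moreover, $\|u(t)\|_{L^\infty(B_1)}=|t|^{-1+o(1)}$.
\end{thm}

For radial solutions the exact rate is known \cite{Miz}; see also \cite{BC2}. Precise non-radial examples are constructed in \cite{CGMN1,CGMN2}. Theorem \ref{first} needs neither symmetry nor a condition on the data, but it does not determine the factor $|t|^{o(1)}$.

\subsection{Entire solutions}
Our last result proves Conjecture 1.11 of \cite{CLW}.

\begin{thm}\label{entire}
Let $u>0$ solve \eqref{eqn} in $\R^2\times\R$, with $\nabla v=K*u$ and $\sup_t\int u\,dx<\infty$. Then $u\equiv U_{\lambda,p}$ for some $\lambda>0$ and $p\in\R^2$.
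\end{thm}

{\bf Notations:}
\begin{itemize}
\item A solution is a pair with $0<u\in C^{2,1}$ and $\nabla v,\nabla^2v$ continuous. If $\xi(t)$ is a $C^1$ curve, then $u(\xi+z,t)$, $\nabla v(\xi+z,t)-\xi'$ is again a solution. We call this passing to a moving frame.
\item $Q_r^-:=B_r\times(-r^2,0]$ in the local estimates below.
\item Constants $c,C$ may depend on the given sequence, but not on $i$. The index $i$ is assumed large and is often omitted.
\end{itemize}

Sections \ref{sec:setting} and \ref{sec:tools} contain preliminaries. Items (1) and (2) of Theorem \ref{main} are proved in Sections \ref{sec:8pi} and \ref{sec:locus}, and items (3) and (4) in Sections \ref{sec:dist} and \ref{sec:limit}. The applications occupy Section \ref{sec:appl}.

\section{Setting}\label{sec:setting}

We often use that $\int_{B_r(x)}|K|\le r$ for all $x$ and $r$. Under \eqref{newton} this gives $\int_{B_1}|\nabla v|\le m(t):=\int_{B_1}u$. So \eqref{H} follows either from a mass bound or from the next lemma.

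\begin{lem}\label{lem:auto}
A bounded solution of \eqref{eqn}, \eqref{newton} in $Q_1$ satisfies
\[G(t):=\int_{-1}^tm^2\le256\pi^2+\frac{64\pi^2}{1-t}.\]
\end{lem}
\begin{proof}
Test the equation with $(r^2-|x|^2)_+$, drop the nonnegative boundary term and let $r\to1$. Since $-2\int_{B_1}u\,x\cdot\nabla v=m^2/2\pi$, we get
\[m(t)\ge\int_{B_1}(1-|x|^2)u\ge\int_{-1}^t\Big(\frac{m^2}{2\pi}-4m\Big)\ge\frac{G(t)}{4\pi}-32\pi .\]
If $G(t)\ge256\pi^2$, then $G'\ge(G/8\pi)^2$ on $(t,1)$. As $G$ is finite there, $G(t)\le64\pi^2/(1-t)$.
\end{proof}

From now until the end of Section \ref{sec:limit} we assume \eqref{H}. For concentric discs $D'\Subset D\Subset B_1$, write
\begin{equation}\label{split}
\nabla v_i=K*(u_i1_D)+\nabla h_i,\qquad\sigma_i(t):=1+\|\nabla h_i(\cdot,t)\|_{C^2(D')},
\end{equation}
where $h_i$ is harmonic in $D$. For $\psi\in C^2_0(D')$, symmetrization gives
\begin{equation}\label{sym}
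\frac{d}{dt}\int\psi u=\int u(\Delta\psi+\nabla h\cdot\nabla\psi)-\frac1{4\pi}\iint_{D\times D}\Theta_\psi(x,y)u(x)u(y),
\end{equation}
where $\Theta_\psi=(\nabla\psi(x)-\nabla\psi(y))\cdot(x-y)/|x-y|^2$ is bounded.

\begin{lem}\label{lem:compact}
The $\sigma_i$ are bounded in $L^2_{loc}(-1,1)$, and $\int_Du_i$ is bounded locally uniformly in $t$. Along a subsequence, $u_i(\cdot,t)dx\rightharpoonup\mu_t$ locally uniformly in $t$, the map $t\mapsto\mu_t$ is weakly continuous, and $\nabla v_i$ converges in distributions.
\end{lem}
\begin{proof}
We have $\int\psi u_i=\int\nabla\psi\cdot\nabla v_i$, so $\int_Du_i$ is bounded in $L^2_{loc}(-1,1)$. The same follows for $\|\nabla h_i\|_{L^1(D)}$, and then for $\sigma_i$. Thus the right side of \eqref{sym} is bounded in $L^1_{loc}$, which gives the mass bound. It is then bounded in $L^2_{loc}$, and the Arzel\`a-Ascoli theorem applies. Finally, $\nabla h_i$ is weakly compact in $L^2_{loc}$.
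\end{proof}

\section{Three basic tools}\label{sec:tools}

The first tool is linear theory for a harmonic drift which is only square integrable in time.

\begin{lem}\label{lem:linear}
Let $w\ge0$ be a weak solution in $Q_1^-$ of
\[w_t=\Delta w-(b+\nabla h)\cdot\nabla w+cw,\]
where $|b|+|c|\le\Lambda$, $h(\cdot,t)$ is harmonic and $\int\|\nabla h\|_{L^\infty(B_1)}^2dt\le\Lambda$. Then, on $Q_{1/2}^-$, a H\"older norm of $w$ and $\sup|\nabla w|$ are at most $C(\Lambda)\|w\|_{L^1(Q_1^-)}$. Moreover, $w(x,s)\le C(\Lambda,\delta)w(y,t)$ for points of $Q_{1/2}^-$ with $t-s\ge\delta>0$.
\end{lem}
\begin{proof}
Compose $w$ with the flow of $\nabla h$ on $B_{7/8}$, over a short time interval of length depending on $\Lambda$. By interior estimates for harmonic functions, this flow is $C^{1/2}$ in time with values in $C^3$, and is close to the identity. The composition solves a uniformly parabolic equation with bounded lower order terms, whose leading coefficients are Lipschitz in space and H\"older in time. Apply the local maximum principle, the $W^{2,1}_p$ estimate and Harnack's inequality \cite[Chapters VI, VII]{Lieberman}, and cover by finitely many intervals.
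\end{proof}

The second tool is the standard $\eps$-regularity theorem, in a form suited to \eqref{H}.

\begin{thm}\label{thm:eps}
For each $\Lambda$ there are $\eps_\ast,C>0$ with the following property. If a solution in $Q_r^-$ satisfies
\[\int_{-r^2}^0\Big(r^{-2}\int_{B_r}|\nabla v|\Big)^2dt\le\Lambda,\qquad\mathfrak m:=\sup_t\int_{B_r}u\le\eps_\ast,\]
then $r^2u+r^3|\nabla u|\le C\mathfrak m$ in $Q_{r/4}^-$.
\end{thm}
\begin{proof}
Take $r=1$ and split $\nabla v$ as in \eqref{split} with $D=B_1$. Then $\int\|\nabla h\|^2_{L^\infty(B_{3/4})}dt\le C$, and this bound is scale invariant. Let $\delta$ be the parabolic distance to the parabolic boundary of $Q_{3/4}^-$. Suppose $\delta^2u$ has a maximum larger than $16$. Rescaling at the maximum point gives a solution with $u(0,0)=1$, with $u\le4$ in $Q_2^-$, and with mass at most $\mathfrak m$. Its Newtonian drift is bounded in $Q_1^-$, so Lemma \ref{lem:linear} gives $1\le C\mathfrak m$. This is false for small $\eps_\ast$. Hence $\delta^2u\le16$, and Lemma \ref{lem:linear} finishes the proof.
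\end{proof}

By Lemma \ref{lem:compact}, one $\Lambda$ serves for all small cylinders in a compact subset of $Q_1$. The same is true in moving frames whose velocities are bounded in $L^2$. Consequently $\Sigma$ is closed, and along a subsequence $u_i$ converges locally uniformly in $Q_1\setminus\Sigma$ to a continuous $\rho\ge0$. Harnack's inequality holds for $u_i$ on compact subsets of $Q_1\setminus\Sigma$, uniformly in $i$.

The third tool measures the distance to the bubbles. Let
\[\F(f):=\int f\log f+\frac1{4\pi}\iint\log|x-y|\,f(x)f(y).\]
The value $\F_0:=\F(U_{\lambda,p})$ is independent of $\lambda$ and $p$.

\begin{thm}\label{thm:stab}
Let $f\ge0$, $f^{1/4}\in C^1_0(\R^2)$ and $\int f=8\pi$. Define $\ell$ and $d$ by
\[\int f^{3/2}=\frac{8\sqrt2\pi}{\ell},\qquad 8\int|\nabla f^{1/4}|^2=(1+d)\int f^{3/2}.\]
Then $d\ge0$, and there is $y\in\R^2$ with
\begin{equation}\label{hell}
\int\big(\sqrt f-\sqrt{U_{\ell,y}}\big)^2\le Cd .
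\end{equation}
If $f$ is supported in $\overline{B_1}$ and $d,\ell\le d_0$, then $|y|\le2$ and
\begin{equation}\label{Fclose}
0\le\F(f)-\F_0\le C\big(d|\log\ell|+\ell^2\big).
\end{equation}
Here $C$ and $d_0>0$ are absolute constants.
\end{thm}
The proof is in Appendix \ref{app}.

\section{The $8\pi$ threshold}\label{sec:8pi}

Let $\Phi(s)=1-s$ for $0\le s\le1/2$ and $\Phi(s)=\frac12(\frac32-s)_+^2$ for $s\ge1/2$. Put $g=-\Phi'$ and $\phi(x)=\Phi(|x|^2)$. Then $\Phi\in C^{1,1}$ and
\begin{equation}\label{Phi}
1-s\le\Phi\le g\le1,\qquad s\Phi''+g-\Phi\ge s1_{\{s<3/2\}} .
\end{equation}
We use \eqref{split}. For $\theta\in\{0,1\}$, let a center $\xi(t)$ and a radius $R(t)$ solve
\begin{equation}\label{flow}
\xi'=\nabla h(\xi,t)+\int_DK(\xi-x)(1-g(s))u\,dx,\qquad R'=\sigma R-\frac\theta R,
\end{equation}
as long as $B_{2R}(\xi)\subset D'$. Here and in the rest of this section $s=|x-\xi|^2/R^2$. Set $m=\int_Du$ and
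\[X=\int\Phi(s)u,\quad G=\int g(s)u,\quad W=\int_{\{s<3/2\}}su,\quad\omega=\int_{D\cap\{s>1/2\}}u .\]
Directly from the definitions,
\begin{equation}\label{elem}
\begin{gathered}
X\le G\le m,\qquad\omega\le2(m-X),\qquad W\le3(m-X),\\
|\xi'|\le\sigma+m/R .
\end{gathered}
\end{equation}

\begin{lem}\label{lem:virial}
There are absolute constants $C$ and $\omega_0\in(0,1)$ such that
\begin{equation}\label{two}
\Big|R^2X'-\frac{G^2}{2\pi}+4G\Big|\le C(1+\omega+\sigma R^2)W,
\end{equation}
and
\begin{equation}\label{one}
R^2X'\ge4(X-8\pi)+W\qquad\text{whenever }\omega\le\omega_0 .
\end{equation}
\end{lem}
\begin{proof}
By translation and scaling, we may compute at an instant when $\xi=0$ and $R=1$. Write $g_x=g(|x|^2)$, so that $\nabla\phi=-2g_xx$. In the Newtonian term split $u=gu+(1-g)u$. The first part contributes $G^2/2\pi$ after symmetrization, and we combine the second with $\xi'$. This gives
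\begin{align*}
X'={}&\frac{G^2}{2\pi}-4G+\int\big[4s\Phi''+2(\sigma-\theta)sg\big]u\\
&+\int u\nabla\phi\cdot(\nabla h-\nabla h(0))+\frac1\pi\iint_{D\times D}k(x,y)u(x)u(y),
\end{align*}
where
\[k(x,y)=g_x(1-g_y)\,x\cdot\Big(\frac{x-y}{|x-y|^2}+\frac y{|y|^2}\Big).\]
The integral containing $h$ is at most $2\sigma\int sgu$ in absolute value.

Let $|x|\le|y|$. The sum $k(x,y)+k(y,x)$ vanishes unless $|x|^2<3/2$ and $|y|^2>1/2$, and we claim that it is then $O(|x|^2)$. If $|x|\le1/2$, then $k(y,x)=0$ and
\[|k(x,y)|\le\frac{|x|^2}{|y||x-y|}\le C|x|^2 .\]
If $|x|>1/2$, the two singular terms add up to
\[\frac{(g_xx-g_yy)\cdot(x-y)}{|x-y|^2}-g_xg_y .\]
This is bounded because $g_xx$ is Lipschitz, and the other terms are bounded too. Therefore the double integral term is at most $C_0\omega W$ in absolute value, which proves \eqref{two}.

Since $G^2/2\pi-4G\ge4(G-8\pi)$, \eqref{Phi} gives
\[X'\ge4(X-8\pi)+(4-2\theta-C_0\omega)W .\]
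This proves \eqref{one}.
\end{proof}

We first recover the quantization of \cite{CLW} under \eqref{H}, following their idea of using both directions of time.

\begin{prop}\label{prop:8pi}
Every atom of $\mu_t$ has mass $8\pi$.
\end{prop}
\begin{proof}
Let $m_0=\mu_{t_0}(\{x_0\})>0$ and $\gamma=m_0^2/2\pi-4m_0$. Given $\delta\in(0,1)$, choose $D$ centered at $x_0$ so that $m\le m_0+\delta$ for $t$ near $t_0$. Solve \eqref{flow} with $\theta=0$ and data $(x_0,r)$ at $t_0$. For small $r$ the solution exists for $|t-t_0|\le r^2$, and $\int\sigma\,dt\le C_Dr$ on this interval.

Use the time $\tau=\int_{t_0}^tR^{-2}$, and let $Z=m_0+\delta-X\ge0$. Then $Z(0)\le2\delta$. By \eqref{elem} and \eqref{two},
\[|Z_\tau+\gamma|\le C(1+\sigma R^2)(Z+\delta),\]
with $C$ depending only on $m_0$. For $0<\tau_0\le1/2$, Gronwall's inequality gives
\[0\le Z(\pm\tau_0)\le2\delta\mp\gamma\tau_0+C(\tau_0+C_Dr)(\delta+|\gamma|\tau_0).\]
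Letting $r\to0$ and then $\delta\to0$ yields $|\gamma|\le C|\gamma|\tau_0$. Hence $\gamma=0$.
\end{proof}

The next bound holds for the solutions themselves, with no error term.

\begin{prop}\label{prop:excess}
Let $(x_0,t_0)\in\Sigma$. For every sufficiently small $r$ and all large $i$,
\[\int\phi\Big(\frac{x-\xi_0}{R_0}\Big)u_i(x,t_1)\,dx\le8\pi\]
whenever $|\xi_0-x_0|\le r$, $0<R_0\le r$ and $|t_1-t_0|\le r^2$.
\end{prop}
\begin{proof}
Choose $D$ centered at $x_0$ so that
\begin{equation}\label{mD}
m\le8\pi+\omega_0/4\qquad\text{for $t$ near } t_0 .
\end{equation}
Suppose the inequality fails. Solve \eqref{flow} with $\theta=1$ and data $(\xi_0,R_0)$ at $t_1$. We have $(R^2)'=2\sigma R^2-2$ and $\int_{t_1}^{t_1+r^2}\sigma\le Cr$. So, for small $r$, $R$ vanishes at some $t_2\le t_1+r^2$, and $t_2-t\le R^2\le2(t_2-t)$. By \eqref{elem}, $\xi$ moves by at most $Cr$, so \eqref{flow} is solvable up to $t_2$.

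While $X>8\pi$, \eqref{elem} gives $\omega\le\omega_0$, and then $X$ increases by \eqref{one}. Hence $X>8\pi$ on $[t_1,t_2)$. But $u_i$ is locally bounded, so $X\to0$ as $R\to0$. This is a contradiction.
\end{proof}

\section{Local structure of the blow up locus}\label{sec:locus}

Let $(x_0,t_0)$, $D$ and $r$ be as in Proposition \ref{prop:excess}. Taking $\xi_0=x_0$, $R_0=r$ and $i\to\infty$ gives
\begin{equation}\label{clean}
\mu_{t_0}=8\pi\delta_{x_0}\quad\text{in } B_r(x_0).
\end{equation}
The next lemma carries this forward in time.

\begin{lem}\label{lem:forward}
Fix $R_0\le r/2$, let $\xi_i^0\to x_0$, and set
\[\eps_i:=8\pi-\int\phi\Big(\frac{x-\xi_i^0}{R_0}\Big)u_i(x,t_0)\,dx .\]
Solve \eqref{flow} with $\theta=0$ and data $(\xi_i^0,R_0)$ at $t_0$. Then $0<\eps_i\to0$. For small $\tau>0$ we have $R_0\le R\le2R_0$ and $|\xi-x_0|\le R_0/40$ on $[t_0,t_0+\tau]$, and
\[\sup_{[t_0,t_0+\tau]}|X-8\pi|+\int_{t_0}^{t_0+\tau}W\,dt\le C\eps_i .\]
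\end{lem}
\begin{proof}
The bounds on $R$ and $\xi$ follow from \eqref{flow} and \eqref{elem}, and $\eps_i\to0$ by \eqref{clean}. By Proposition \ref{prop:excess}, $Z:=8\pi-X\ge0$. While $Z\le\omega_0/4$, \eqref{mD} and \eqref{elem} give $\omega\le\omega_0$, so $R^2Z'\le4Z-W$. Gronwall's inequality shows that $Z\le C\eps_i$ throughout, and bounds $\int W$. Finally $\eps_i>0$, because $W>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1), (2)]
{\bf Step 1. The alternative.} By Proposition \ref{prop:8pi}, each time slice $\Sigma_t$ is locally finite, so $B_1\setminus\Sigma_t$ is connected. Suppose $\rho$ vanishes at a point $(x_1,t_1)\notin\Sigma$. By Harnack's inequality, $\rho(\cdot,t)\equiv0$ for $t=t_1$ and for all slightly smaller $t$. The set of times with $\rho(\cdot,t)\equiv0$ is also closed, since $\rho$ is continuous on the open set $Q_1\setminus\Sigma$. So this set is $\{t\le T_\ast\}$ for some $T_\ast\in[-1,1]$, and $\rho>0$ for $t>T_\ast$.

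If $(x_0,t_0)\in\Sigma$, Lemma \ref{lem:forward} shows that $\rho=0$ in an annulus around $x_0$ for $t_0<t<t_0+\tau$. Hence $t_0<T_\ast$. This proves (1).

{\bf Step 2. The curves.} Take $D$ centered at $x_0$ with $\overline D\subset B_r(x_0)$. For $t$ near $t_0$, $\mu_t$ is a sum of atoms of mass $8\pi$. By \eqref{clean} and weak continuity, $\mu_t=8\pi\delta_{q(t)}$ on $\overline D$, with $q$ continuous. Therefore
\[\nabla v=-4\frac{x-q}{|x-q|^2}+\nabla h\quad\text{in } D,\]
where $\nabla h$ is the weak limit of $\nabla h_i$. In \eqref{sym}, let $\psi$ equal a coordinate function near $x_0$. Then $\Theta_\psi$ vanishes near $(x_0,x_0)$, and the limit of \eqref{sym} is $q'=\nabla h(q,t)\in L^2$. This is \eqref{motion}, and (2) follows because $\Sigma$ is closed.
\end{proof}

\section{Distance to the bubbles}\label{sec:dist}

In this section and the next we work near one point of $\Sigma$, which we take to be $(0,0)$. After a dilation independent of $i$, Proposition \ref{prop:excess} holds with $r=R_1$, where $R_1\ge5$ is an absolute constant fixed in Lemma \ref{lem:deficit}. We write $\T$ for a closed time interval centered at $0$. It is independent of $i$ and will be shortened finitely many times. We may assume that, for $t\in\T$, $\mu_t=8\pi\delta_{q(t)}$ in $B_4$ and $|q(t)|\le1/20$. From now on $\sigma$ is defined by \eqref{split} with $D=B_2$ and $D'=B_1$.

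Take $\zeta\in C_0^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{1/2}$. Put $\eta=\zeta^4$ and
\[f=\eta u,\quad m=\int f,\quad p=\frac1m\int xf,\quad z=x-p(t),\quad I_k=\int|z|^kf .\]
Then $p\to q$ uniformly. As in \cite[Section 2]{CLW}, $f$ solves
\begin{equation}\label{feq}
f_t=\Delta f-\dv\big(f(K*f+V)\big)+S,
\end{equation}
where $V=\nabla v-K*f$ and $S=-2\nabla u\cdot\nabla\eta-u\Delta\eta+u\nabla v\cdot\nabla\eta$. The small parameters are
\[\eps:=8\pi-\int\phi\Big(\frac{x-p(0)}2\Big)u(x,0)\,dx,\qquad L:=|\log\eps|,\qquad\ls:=\sqrt{\eps/L}.\]
By Lemma \ref{lem:forward} with $R_0=2$, we have $0<\eps\to0$.

\subsection{Mass and moments}

\begin{lem}\label{lem:moments}
For $t\in\T$ we have $u+|\nabla u|\le C\eps$ on $\{1/8\le|x|\le3\}$, and
\[|m-8\pi|+I_2\le C\eps,\qquad|m'|+|I_2'|\le C\sigma\eps,\]
\begin{equation}\label{center}
|p'-V(p)|\le C\sigma(I_1+\eps).
\end{equation}
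\end{lem}
\begin{proof}
By Lemma \ref{lem:forward}, $u\le C\eps$ at some point of $(B_1\setminus B_{1/2})\times(\tau/2,\tau)$. Lemma \ref{lem:linear} then gives the first claim on a shorter interval $\T$. It follows that
\begin{equation}\label{VS}
|S|\le C\sigma\eps,\qquad\|V\|_{C^1(B_1)}+\|V\|_{C^2(B_{1/4})}\le C\sigma .
\end{equation}
Also $\dv V=0$ in $B_{1/2}$.

At some positive time in $\T$ we have $W\le C\eps$. At that time $I_2\le CW$ and $|m-X|\le CW$, so $|m-8\pi|+I_2\le C\eps$. By \eqref{feq},
\[m'=\int S,\qquad mp'=\int fV+\int zS,\]
\[I_2'=4m-\frac{m^2}{2\pi}+2\int f\,z\cdot(V-V(p))+\int|z|^2S .\]
The remaining claims follow from \eqref{VS} and Gronwall's inequality, used in both directions of time.
\end{proof}

\subsection{Closeness at most times}
Let $\kappa=m/8\pi$ and $\bar f=f/\kappa$. Let $\ell(t)$, $d(t)$, $y(t)$ be given by Theorem \ref{thm:stab} for $\bar f$. Half of the mass of $\bar f$ lies in a disc of radius $C\sqrt\eps$, so H\"older's inequality gives $\ell\le C\sqrt\eps$.

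\begin{lem}\label{lem:deficit}
We have
\[\int_\T\frac{d+|\kappa-1|}{\ell}\,dt\le C\sqrt{\eps L},\qquad\int_\T\sqrt d\,dt\le C\sqrt\eps .\]
\end{lem}
\begin{proof}
{\bf Step 1. The evolution of $\sqrt f$.} By \eqref{eqn},
\[\partial_t\sqrt u=\Delta\sqrt u-\dv(\sqrt u\,\nabla v)+4|\nabla u^{1/4}|^2-\tfrac12u^{3/2}.\]
Multiply by $2\zeta^2$ and integrate. All terms caused by the cut-off lie in the annulus where $u\le C\eps$. Hence
\begin{equation}\label{sqrt}
\begin{aligned}
2\frac d{dt}\int\sqrt f&=8\int|\nabla f^{1/4}|^2-\int f^{3/2}+O(\sigma\sqrt\eps)\\
&=8\pi\sqrt{2\kappa}\,\frac{d+1-\kappa}{\ell}+O(\sigma\sqrt\eps).
\end{aligned}
\end{equation}
The Cauchy-Schwarz inequality with weight $\eps+|z|^2$ gives $\int\sqrt f\le C\sqrt{\eps L}$.

{\bf Step 2. The excess mass.} We claim that
\begin{equation}\label{kappa}
\kappa-1\le d/2+C\ell\sqrt{\eps L}.
\end{equation}
Since $|\kappa-1|\le C\eps$, this is clear if $d\ge d_0$ or $\ell\ge\ls$. Otherwise $|y|\le2$. Apply Proposition \ref{prop:excess} with center $y$ and radius $R_1$. By \eqref{Phi} and \eqref{hell},
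\[m-8\pi\le R_1^{-2}\int|x-y|^2f\le C_0R_1^{-2}\big(\ell^2|\log\ell|+d\big),\]
where $C_0$ is absolute. Fix $R_1$ with $R_1^2\ge C_0$. Since $\ell|\log\ell|\le C\sqrt{\eps L}$ for $\ell\le\ls$, this proves \eqref{kappa}.

{\bf Step 3.} By \eqref{kappa},
\[d+1-\kappa\ge\tfrac14(d+|\kappa-1|)-C\ell\sqrt{\eps L}.\]
Integrating \eqref{sqrt} gives the first estimate. Next, by rearrangement and \eqref{hell},
\[c\,\ell^2|\log\ell|\le\int\min(|z|^2,1)\,U_{\ell,y}\le C(\eps+d).\]
As $|\log\ell|\ge cL$, we get $\ell\le C\sqrt{(\eps+d)/L}$. The first estimate now gives $\int_\T d/\sqrt{\eps+d}\,dt\le C\sqrt\eps$. The second follows because $\sqrt d\le d/\sqrt{\eps+d}+\sqrt\eps$.
\end{proof}

\subsection{Closeness at all times}

\begin{lem}\label{lem:diss}
Let $Y=\nabla\log f-K*f$. Then $\int_\T\int f|Y|^2\le C\eps L^2$.
\end{lem}
\begin{proof}
Let $v_f=-\frac1{2\pi}\log|\cdot|*f$. Since $\int fY=0$, \eqref{feq} gives
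\[\frac d{dt}\F(f)=-\int f|Y|^2+\int fY\cdot(V-V(p))+\int S(\log f+1-v_f).\]
The second term is at most $\frac12\int f|Y|^2+C\sigma^2\eps$. The third is $O(\sigma\eps L)$. Indeed, on the support of $S$ the function $v_f$ is bounded, $u|\log u|\le C\eps L$, and $|S\log\eta|\le C\sigma\eps$. The one remaining term contains $\log u\,\nabla u=\nabla(u\log u-u)$ and is integrated by parts.

By Lemma \ref{lem:deficit}, both the first and the last quarter of $\T$ contain a time at which $d+|\kappa-1|\le C\ell\sqrt{\eps L}$. At these two times $(d+|\kappa-1|)|\log\ell|\le C\eps L^2$. We have
\[\F(f)=\kappa^2\F(\bar f)+\kappa(1-\kappa)\int\bar f\log\bar f+8\pi\kappa\log\kappa,\]
and $|\int\bar f\log\bar f|\le C|\log\ell|$ by Jensen's inequality. So \eqref{Fclose} gives $|\F(f)-\F_0|\le C\eps L^2$ at both times. Integrate between them, and halve $\T$.
\end{proof}

Let $\G:=\{t\in\T:d(t)\le\eps L^{10}\}$. By Lemma \ref{lem:deficit}, $|\T\setminus\G|\le CL^{-5}$.

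\begin{lem}\label{lem:good}
Uniformly for $t\in\G$, we have $\ell\le C\ls$, $|y-p|=o(\ls)$ and
\begin{equation}\label{tensor}
\int_{\{|z|<L^{-6}\}}z\otimes z\,f=8\pi\ell^2|\log\ell|\,\mathrm{Id}+o(\eps).
\end{equation}
For every $t\in\T$ there is $t'\in\G$ with $|t-t'|\le L^{-4}$ such that
\begin{equation}\label{W1}
\int\psi(z)f\,dx\,\Big|_{t'}^{t}=o(\ls),
\end{equation}
uniformly over $1$-Lipschitz $\psi$ with $\psi(0)=0$. Moreover, $I_1\le C\ls$ on $\T$.
\end{lem}
\begin{proof}
Let $t\in\G$, $U=U_{\ell,y}$ and $e=|\sqrt{\bar f}-\sqrt U|$. Then $|\bar f-U|\le2e\sqrt U+e^2$. By \eqref{hell} and $\ell\le C\sqrt\eps$,
\begin{align*}
\int_{B_3(y)}|x-y|\,|\bar f-U|&\le C\sqrt d\,\ell|\log\ell|^{1/2}+Cd\le C\eps L^{10},\\
\int_{B_{2L^{-6}}(y)}|x-y|^2|\bar f-U|&\le C\sqrt d\,\ell L^{-6}+CdL^{-12}=o(\eps).
\end{align*}
The first line gives $|y-p|\le C\eps L^{10}$ and $I_1\le C\ell+C\eps L^{10}$. Since replacing $y$ by $p$ costs $o(\eps)$, the second line shows that the left side of \eqref{tensor} equals
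\[8\pi\ell^2\big(|\log\ell|+O(\log L)\big)\mathrm{Id}+o(\eps).\]
Its trace is at most $I_2\le C\eps$. Hence $\ell\le C\ls$, and \eqref{tensor} follows.

By \eqref{feq} and \eqref{center},
\begin{align*}
\Big|\frac d{dt}\int\psi(z)f\Big|&=\Big|\int f\,\nabla\psi\cdot(V-p'-Y)+\int\psi S\Big|\\
&\le C\Big(\int f|Y|^2\Big)^{1/2}+C\sigma\sqrt\eps .
\end{align*}
By Lemma \ref{lem:diss}, the integral of this over a time interval of length $L^{-4}$ is at most $C\sqrt\eps/L=o(\ls)$. Every such interval in $\T$ meets $\G$, so \eqref{W1} holds. Taking $\psi=|z|$ gives the last claim.
\end{proof}

\section{Limit equations}\label{sec:limit}

We now use the moving frame $z=x-p(t)$ and write $r=|z|$. Its velocity is bounded in $L^2$ by \eqref{center}.

\subsection{Barriers}
The mass of $f$ outside $\{|z|<r/2\}$ is at most $C\min(\ls/r,\eps/r^2)$. By Theorem \ref{thm:eps}, there is a constant $\Gamma_0$ such that
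\begin{equation}\label{rough}
u\le C\min(\ls r^{-3},\eps r^{-4})\qquad\text{for }\Gamma_0\ls/2\le r\le1/4,\ t\in\T .
\end{equation}
For $\Gamma_0\ls\le r\le1/8$, write $\nabla v-p'=-4z/r^2+E$. Use the identity
\[|K(z-z')-K(z)|=\frac{|z'|}{2\pi|z||z-z'|},\]
with \eqref{rough} for $|z-z'|<r/2$ and with $I_1\le C\ls$ elsewhere. Together with Lemma \ref{lem:moments} and \eqref{VS}, this gives
\begin{equation}\label{E}
|E|\le C(\ls r^{-2}+\sigma r).
\end{equation}
In this region $\mathcal Lu=0$, where
\[\mathcal L:=\mathcal L_0+E\cdot\nabla-u,\qquad\mathcal L_0:=\partial_t-\Delta-4r^{-2}z\cdot\nabla .\]
On radial functions $\mathcal L_0$ is the heat operator of $\R^6$, and $\mathcal L_0r^{-k}=k(4-k)r^{-k-2}$. If $\psi>0$ is radial and $r|\psi_r|\le10\psi$, then \eqref{rough} and \eqref{E} give
\begin{equation}\label{pert}
|\mathcal L\psi-\mathcal L_0\psi|\le C_1(\ls r^{-3}+\sigma)\psi .
\end{equation}

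Let $M=2C_1$, and enlarge $\Gamma_0$ so that $\Gamma_0\ge12M$. For $\Gamma\ge\Gamma_0$ and $t_1\in\T$, set
\[s=t-t_1+\Gamma^2\ls^2,\quad\beta=\exp\Big(C_1\int_{t_1}^t\sigma\Big),\quad H=\int_s^\infty\tau^{-3}e^{-r^2/4\tau}d\tau .\]
Then $\mathcal L_0H=0$, and $H$ is comparable to $(r^2+s)^{-2}$ with absolute constants. Define
\[\psi_\pm=\beta^{\pm1}r^{-4}\Big(1\mp\frac{M\ls}r\Big),\qquad\psi_0=\beta\Big(1+\frac{M\ls}r\Big),\]
\[\psi_1=\beta H\Big(1+\frac{M\ls}r-\frac{5M\ls}{\sqrt s}\Big).\]

\begin{lem}\label{lem:barrier}
For $\Gamma\ls\le r\le1/8$ and $t\ge t_1$, the functions $\psi_+$, $\psi_0$, $\psi_1$ are supersolutions of $\mathcal L$, and $\psi_-$ is a subsolution. Moreover, after shortening $\T$,
\begin{equation}\label{upper}
u\le C(\ls^2r^{-4}+\eps)\qquad\text{for }\Gamma_0\ls\le r\le1/8,\ t\in\T .
\end{equation}
\end{lem}
\begin{proof}
All the brackets lie in $[1/2,3/2]$, and the factor $\beta$ absorbs the term $C_1\sigma$ in \eqref{pert}. For $\psi_\pm$ and $\psi_0$ the claim follows from $\mathcal L_0r^{-5}=-5r^{-7}$ and $\mathcal L_0r^{-1}=3r^{-3}$.

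For $\psi_1$, let $k=-rH_r/H$. Then $0\le k\le r^2/2s$, and $k\le4$ because $r^4H$ increases in $r$. Treating $k\le1$ and $k>1$ separately, we find
\[\mathcal L_0\big(H(r^{-1}-5s^{-1/2})\big)=H\big((3-2k)r^{-3}+\tfrac52s^{-3/2}\big)\ge Hr^{-3}.\]
So $\mathcal L\psi_1\ge0$ by \eqref{pert}.

Take $\Gamma=\Gamma_0$ and let $t_1$ be the left end of $\T$. By \eqref{rough}, $u\le C(\ls^2\psi_++\eps\psi_1)$ on the parabolic boundary of the region, and hence inside it. As $\psi_1\le C(t-t_1)^{-2}$, \eqref{upper} follows.
\end{proof}

\subsection{The equation for the scale}
By Lemma \ref{lem:linear}, along a subsequence $u/\eps$ converges locally uniformly away from the curve to some $\hat w\ge0$. It is bounded near the curve, by \eqref{upper} and $\ls^2=o(\eps)$. It solves $\hat w_t=\Delta\hat w-\nabla v\cdot\nabla\hat w$. By \eqref{motion}, in the variable $z=x-q(t)$ this reads
\[\mathcal L_0\hat w+E_\infty\cdot\nabla\hat w=0,\qquad|E_\infty|\le\sigma_\infty(t)|z|,\quad\sigma_\infty\in L^2,\]
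where $E_\infty=\nabla h(q+z,t)-\nabla h(q,t)$.

\begin{lem}\label{lem:cont}
$\hat w$ extends continuously to $z=0$.
\end{lem}
\begin{proof}
Let $t_0$ be an interior point of $\T$, and $\mathcal C_R=\{0<|z|<R,\ |t-t_0|<R^2\}$. Choose an affine function $\tilde w$ of $\hat w$ which has infimum $0$ and supremum $1$ in $\mathcal C_R$, and is at least $1/2$ at a point with $|z|=R/2$, $t=t_0-R^2/2$. By Lemma \ref{lem:linear}, $\tilde w\ge c$ for $|z|=R/2$ and $|t-t_0|\le R^2/4$. With $t_1=t_0-R^2/4$, the function
\[c\Big(\frac{|z|^2+2(t-t_1)}{R^2}-\frac14-\int_{t_1}^t\sigma_\infty\Big)-\frac\delta{|z|}\exp\int_{t_1}^t\sigma_\infty\]
is a subsolution in $\{0<|z|<R/2\}$ for every $\delta>0$. It lies below $\tilde w$ on the parabolic boundary and near $z=0$. The weak maximum principle holds on annuli, by the usual energy estimate for drifts in $L^2_tL^\infty_z$. Letting $\delta\to0$ gives $\tilde w\ge c/10$ in $\mathcal C_{R/4}$ for small $R$. Thus the oscillation of $\hat w$ decays geometrically.
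\end{proof}

Let $\chi$ be a radial cut-off function with $\chi=1$ in $B_{1/2}$ and support in $B_1$. For $\delta\le1/8$ put
\[\chi_\delta=\chi(z/\delta),\quad f_\delta=\chi_\delta u,\quad m_\delta=\int f_\delta,\quad I_{2,\delta}=\int|z|^2f_\delta .\]
By Lemma \ref{lem:moments}, $(m-8\pi)/\eps$ and $I_2/\eps$ converge uniformly along a subsequence. Subtracting the corresponding integrals of $\hat w$, we obtain continuous functions $b$ and $A\ge0$ on $\T$ such that
\[\lim_i\frac{m_\delta-8\pi}\eps=b+O(\delta^2),\qquad\lim_i\frac{I_{2,\delta}}\eps=A+O(\delta^4).\]
By \eqref{upper}, the region $L^{-6}<r<\delta$ contributes at most $C\ls^2\log L+C\eps\delta^4$ to the second moment. So \eqref{tensor} gives, uniformly on $\G$,
\begin{equation}\label{iso}
\begin{gathered}
\int z\otimes z\,f_\delta=8\pi\ell^2|\log\ell|\,\mathrm{Id}+o(\eps)+O(\eps\delta^4),\\
16\pi\ell^2|\log\ell|=(A+o(1))\eps .
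\end{gathered}
\end{equation}

\begin{prop}\label{prop:law}
In the interior of $\T$ we have $b'=8\pi\hat w(q(t),t)$, $A'=-4b$ and $A>0$.
\end{prop}
\begin{proof}
In Steps 1 and 2 we divide by $\eps$, integrate in time, and let first $i\to\infty$ and then $\delta\to0$.

{\bf Step 1.} We have
\[m_\delta'=\int u\big(\Delta\chi_\delta-4r^{-2}z\cdot\nabla\chi_\delta+E\cdot\nabla\chi_\delta\big).\]
The last term disappears by \eqref{E} and \eqref{upper}. Since $\int(\Delta\chi_\delta-4r^{-2}z\cdot\nabla\chi_\delta)=8\pi$, Lemma \ref{lem:cont} gives the equation for $b$.

{\bf Step 2.} The function $f_\delta$ solves an equation of the form \eqref{feq}, with a source supported in $\{\delta/2\le r\le\delta\}$. After integrating the source by parts,
\begin{align*}
I_{2,\delta}'={}&4m_\delta-\frac{m_\delta^2}{2\pi}+2\int f_\delta\,z\cdot\big(K*(f-f_\delta)+V-p'\big)\\
&+O\Big(\sigma\int_{\{\delta/2<r<\delta\}}u\Big).
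\end{align*}
The first two terms equal $-4(m_\delta-8\pi)+O(\eps^2)$. The last is $O(\sigma(\ls^2\delta^{-2}+\eps\delta^2))$. Since $|K*(f-f_\delta)|\le C_\delta\eps$, this field contributes at most $C_\delta\eps\ls$. By \eqref{center} and \eqref{VS},
\[V-p'=\nabla V(p)z+O\big(\sigma(\ls+r^2)\big),\]
and the error contributes $O(\sigma(\ls^2+\delta\eps))$.

There remains $2\nabla V(p):\int z\otimes z\,f_\delta$. The matrix $\nabla V(p)$ is trace free. So by \eqref{iso} this term is $\sigma(o(\eps)+O(\eps\delta^4))$ on $\G$. Elsewhere it is $O(\sigma\eps)$, and $\int_{\T\setminus\G}\sigma\to0$. Hence $A'=-4b$.

{\bf Step 3.} By the first two steps, $A$ is concave. If it vanished at an interior point, then $A\equiv0$ and $b\equiv0$. But the definition of $\eps$ and \eqref{Phi} give $\eps\le8\pi-m_\delta(0)+I_{2,\delta}(0)/4$. So $1\le A(0)/4-b(0)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main} (3), (4)}
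Shorten $\T$ so that $A\ge c>0$ on it, and define
\[\lambda(t)^2:=\frac{A(t)}{8\pi}\ls^2,\qquad U:=U_{\lambda(t),p(t)} .\]

{\bf Step 1. The core.} By \eqref{iso}, $|\log\ell|/L\to1/2$ and $\ell/\lambda\to1$ uniformly on $\G$. By \eqref{hell} and Lemma \ref{lem:good}, the functions $\ls^2u(p(t)+\ls\,\cdot\,,t)$ converge weakly to $U_{\sqrt{A(t)/8\pi},0}$, uniformly for $t\in\T$. In particular they have uniformly small mass in small discs. By Theorem \ref{thm:eps} they are locally bounded in $C^1$. Hence $u/U\to1$ uniformly on $\{r\le\Gamma\ls\}\times\T$, for every fixed $\Gamma$.

{\bf Step 2. The neck.} Given a small $\delta>0$, choose $\Gamma$ large and $\tau$ small, independently of $i$ and $t_1$, so that the following quantities lie in $[1-\delta,1+\delta]$ for $t\in[t_1,t_1+\tau]\subset\T$:
\[\beta(t),\qquad\frac{\lambda(t)^2}{\lambda(t_1)^2},\qquad1\pm\frac M\Gamma,\qquad\frac{r^4U}{8\lambda(t)^2}\ \text{ for } r\ge\Gamma\ls .\]
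We claim that in $\{\Gamma\ls\le r\le1/8\}\times[t_1,t_1+\tau]$,
\begin{align*}
u&\le(1+C\delta)\,8\lambda(t_1)^2\psi_++C\ls^2\psi_1+C\eps\psi_0,\\
u&\ge(1-C\delta)\,8\lambda(t_1)^2\psi_--C\ls^2\psi_1,
\end{align*}
with $C$ independent of $\delta$. On the inner boundary this follows from Step 1. On the rest of the parabolic boundary $\psi_1\ge cr^{-4}$, so it follows from \eqref{upper} and $u>0$. Lemma \ref{lem:barrier} then proves the claim.

At $t=t_1+\tau$ we have $\ls^2\psi_1\le C\ls^2\tau^{-2}=o(\eps)$. Since $\delta$ and $t_1$ are arbitrary,
\[u=(1+o(1))U+O(\eps)\qquad\text{for } r\le1/8\]
on a shorter interval $\T$. With one fixed $\delta$, the lower bound also gives $u\ge c\ls^2$ on a small fixed circle $\{r=r_0\}$.

{\bf Step 3. Conclusion.} Put $\lambda_i=\lambda(0)$ and $a=A/A(0)$. Then $\lambda_i^2|\log\lambda_i|/\eps\to A(0)/16\pi$, so $w=16\pi\hat w/A(0)$. Step 2 gives \eqref{expansion} on $\T$, and Proposition \ref{prop:law} gives
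\[a''=-\frac{32\pi\hat w(q(t),t)}{A(0)}=-2w(q(t),t).\]

To pass to all of $J$, let $x_i(t)$ be a maximum point of $u_i(\cdot,t)$ near $q(t)$, and define $\Lambda_i(t)^2=8/u_i(x_i(t),t)$. By the expansion, $x_i-p=o(\ls)$ and $\Lambda_i/\lambda\to1$ uniformly on $\T$. So the expansion also holds with the parameters $\Lambda_i,x_i$, which do not depend on the localization. Cover $J$ by countably many such intervals and take a diagonal subsequence. For a fixed $t_0\in J$, set $\lambda_i=\Lambda_i(t_0)$ and $a=\lim\Lambda_i^2/\lambda_i^2$. This gives (3) and \eqref{law} on $J$.

Finally, Harnack's inequality carries the bounds $c\lambda_i^2\le u_i\le C\lambda_i^2|\log\lambda_i|$ from a small circle around the curve to every compact subset of $(B_1\times J)\setminus\Sigma$. Lemma \ref{lem:linear} then gives the convergence in (4). \qed

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{harnack}]
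Suppose the inequality fails with $C=i$ for solutions $u_i$. Then $\mathcal M_i:=\sup_{B_{1/2}}u_i(\cdot,0)\to\infty$, and Theorem \ref{main} applies by Lemma \ref{lem:auto}. Along a subsequence the supremum is attained near one curve of $\Sigma$, so $\mathcal M_i\le C\lambda_i^{-2}$ by \eqref{expansion}. By item (4),
\[\inf_{B_{1/2}}u_i(\cdot,0)\le C\lambda_i^2|\log\lambda_i|\le C\,\frac{\log\mathcal M_i}{\mathcal M_i},\]
a contradiction.

For sharpness, let $\gamma(x)=e^{-|x|^2/4}/4\pi$ and $\delta\to0$. Solve the Cauchy problem on $\R^2$ with
\[u(x,-1)=(8\pi-2\delta)\delta^{-2}\gamma(x/\delta)+\delta\gamma(x).\]
The mass is $8\pi-\delta$, so the solution is global \cite{BDP}. It is radial, so \eqref{newton} holds in $B_1$. Its second moment has derivative at most $4\delta$, so it stays below $C\delta$ for $|t|\le1$. Hence $\mu_t=8\pi\delta_0$, and \eqref{expansion} gives $c\lambda^2|\log\lambda|\le\delta$, where $\lambda^{-2}$ is comparable to $\sup_{B_{1/2}}u(\cdot,0)$.

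We have $\nabla v=-\vartheta x/|x|^2$ with $0\le\vartheta\le4$. Therefore $\delta(t+2)^{-3}\gamma(x/\sqrt{t+2})$ is a subsolution of $\partial_t-\Delta+\nabla v\cdot\nabla$, while $u$ is a supersolution. It follows that $\inf_{B_{1/2}}u(\cdot,0)\ge c\delta\ge c\lambda^2|\log\lambda|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{first}]
Let $t_i\to0^-$ and $r_i=\sqrt{-t_i}$, and pass to a subsequence satisfying \eqref{tangent}. By scaling and exhaustion, Theorem \ref{main} applies to the rescaled solutions in $\R^2\times(-\infty,0)$. It gives positive concave functions $a_1,\dots,a_N$ on $(-\infty,0)$.

By \eqref{expansion}, $u(t_i)$ is $L^1$-close to a sum of $N$ bubbles in $B_{Rr_i}$, for a large fixed $R$. These carry mass $m-o(1)$. So the mass in $B_\delta\setminus B_{Rr_i}$ is $\int_{B_\delta}u_0+o(1)$, uniformly for $t\in[3t_i,t_i]$. Outside $B_\delta$, $u(t)\to u_0$ uniformly. Hence the $L^1$ distance from $u(t_i)-u_0$ to the sums of $N$ bubbles tends to zero. As $t_i$ was arbitrary, the decomposition follows.

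Let $\mathcal M(t)=\|u(t)\|_{L^\infty}$. By the same smallness and Theorem \ref{thm:eps}, $u\le C/|t_i|$ outside $B_{2Rr_i}$ for $t\in[2t_i,t_i]$. The bubbles are much higher, so $|t_i|\mathcal M(t_i)\to\infty$ and the maximum is attained at a bubble. A positive concave function on $(-\infty,0)$ satisfies $a(-2)\le2a(-1)$. Thus
\[\limsup_{t\to0^-}\frac{\mathcal M(t)}{\mathcal M(2t)}\le2 .\]
Iterating gives $\mathcal M(t)\le C_\gamma|t|^{-1-\gamma}$ for every $\gamma>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
Fix $t_1\in\R$ and let $u_i(x,t)=i^2u(ix,t_1+i^2t)$. The mass bound gives \eqref{H}, and $\mu_0=m\delta_0$ with $m=\int u(\cdot,t_1)>0$. By \eqref{expansion}, there are bubbles $U_i$ with $\|u_i(\cdot,0)-U_i\|_{L^1(B_r)}\to0$ for some $r>0$. Both functions have mass $o(1)$ outside $B_r$. Scaling back, $u(\cdot,t_1)$ is a limit of bubbles in $L^1(\R^2)$.

If the parameters of a sequence of bubbles leave every compact subset of $(0,\infty)\times\R^2$, then a subsequence tends to zero almost everywhere. So $u(\cdot,t_1)$ is itself a bubble. Thus $\nabla u=u\nabla v$ at every time, and $u_t\equiv0$.
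\end{proof}

\appendix
\section{Proof of Theorem \ref{thm:stab}}\label{app}

The inequality $d\ge0$ is due to del Pino and Dolbeault \cite{DD}. As in Carlen-Figalli \cite{CF}, we use Bakry's lifting to $\R^4$ and the Bianchi-Egnell theorem \cite{BE}. That theorem states that, for $F\in\dot H^1(\R^4)$,
\[\|\nabla F\|_2^2-\frac{8\pi}{\sqrt6}\|F\|_4^2\ge c\inf_P\|\nabla(F-P)\|_2^2,\]
where $P$ ranges over the functions $\gamma(k^2+|X-X_0|^2)^{-1}$ with $\gamma\in\R$, $k>0$ and $X_0\in\R^4$.

{\bf Step 1. Proof of \eqref{hell}.} By scaling, assume $\ell=1$. Let $\psi=(f/8)^{1/4}$, so that
\[\int\psi^4=\pi,\qquad\int\psi^6=\frac\pi2,\qquad\int|\nabla\psi|^2=(1+d)\frac\pi2 .\]
For $(x,x')\in\R^2\times\R^2$ let $F=\psi(x)^2/(1+\psi(x)^2|x'|^2)$. Integration in $x'$ gives
\[\int F^4dx'=\frac\pi3\psi^6,\quad\int|\nabla_{x'}F|^2dx'=\frac{2\pi}3\psi^4,\quad\int|\nabla_xF|^2dx'=\frac{4\pi}3|\nabla\psi|^2 .\]
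So the Sobolev deficit of $F$ equals $2\pi^2d/3$. Hence $d\ge0$, and some $P$, centered at $X_0=(y,y')$, satisfies
\[\|\nabla(F-P)\|_2+\|F-P\|_4\le C\sqrt d .\]

We may assume that $d$ is small. Put $\Psi=k/(k^2+|x-y|^2)$ and $\alpha=|\gamma|/k$. For each $x$, apply the triangle inequality in $L^2(dx')$ to $\nabla_{x'}F$ and $\nabla_{x'}P$, and in $L^4(dx')$ to $F$ and $P$. This yields
\[\|\psi^2-\alpha\Psi\|_{L^2(\R^2)}+\|\psi^{3/2}-\alpha k^{1/4}\Psi^{3/4}\|_{L^4(\R^2)}\le C\sqrt d .\]
Since $\|\psi^2\|_2=\|\Psi\|_2=\sqrt\pi$, we get $\alpha=1+O(\sqrt d)$. On $B_k(y)$, $\Psi$ is comparable to $1/k$. By Chebyshev's inequality, this disc contains a point at which both
\[\psi^2=(1+O(\sqrt d))\Psi\quad\text{and}\quad\psi^{3/2}=(1+O(\sqrt d))k^{1/4}\Psi^{3/4}.\]
Hence $k=1+O(\sqrt d)$. As $\sqrt f=\sqrt8\,\psi^2$ and $\sqrt{U_{k,y}}=\sqrt8\,\Psi$, \eqref{hell} follows.

{\bf Step 2. Proof of \eqref{Fclose}.} Let $U=U_{\ell,y}$. By \eqref{hell}, most of the mass of $U$ lies in $B_1$, so $|y|\le2$. The lower bound in \eqref{Fclose} is the logarithmic Hardy-Littlewood-Sobolev inequality \cite{CL}, which says that the bubbles minimize $\F$ among densities of mass $8\pi$.

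The function $\log U+\frac1{2\pi}\log|\cdot|*U$ is constant, and $\int(f-U)=0$. Therefore, with $\vartheta=f/U$,
\[\F(f)-\F_0=\int f\log\vartheta-\frac12\int|K*(f-U)|^2\le\int U(\vartheta\log\vartheta-\vartheta+1).\]
We compare the last integral with \eqref{hell} by truncation, as in \cite{WS}. Where $\vartheta\le\ell^{-16}$, the integrand is at most $C|\log\ell|(\sqrt f-\sqrt U)^2$. Where $\vartheta>\ell^{-16}$, it is at most $C\ell^4f^{3/2}U^{-1/2}$. Since $U\ge c\ell^2$ on $B_1$ and $\int f^{3/2}=C/\ell$, this part contributes at most $C\ell^2$. \qed

\begin{thebibliography}{99}

\bibitem{BE} G. Bianchi and H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{BCKZ} P. Biler, T. Cie\'slak, G. Karch and J. Zienkiewicz, Local criteria for blowup in two-dimensional chemotaxis models, Discrete Contin. Dyn. Syst. 37 (2017), 1841--1856.

\bibitem{BCC} A. Blanchet, E. Carlen and J. A. Carrillo, Functional inequalities, thick tails and asymptotics for the critical mass Patlak-Keller-Segel model, J. Funct. Anal. 262 (2012), 2142--2230.

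\bibitem{BDP} A. Blanchet, J. Dolbeault and B. Perthame, Two-dimensional Keller-Segel model: optimal critical mass and qualitative properties of the solutions, Electron. J. Differential Equations 2006, No. 44.

\bibitem{BLS} H. Brezis, Y. Y. Li and I. Shafrir, A sup+inf inequality for some nonlinear elliptic equations involving exponential nonlinearities, J. Funct. Anal. 115 (1993), 344--358.

\bibitem{BM} H. Brezis and F. Merle, Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions, Comm. Partial Differential Equations 16 (1991), 1223--1253.

\bibitem{BC1} F. Buseghin and C. Collot, Determination of the long-time dynamics for the 2D Keller-Segel equation at critical mass, arXiv:2606.20866.

\bibitem{BC2} F. Buseghin and C. Collot, Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller-Segel system, arXiv:2606.20870.

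\bibitem{CF} E. Carlen and A. Figalli, Stability for a GNS inequality and the log-HLS inequality, with application to the critical mass Keller-Segel equation, Duke Math. J. 162 (2013), 579--625.

\bibitem{CL} E. Carlen and M. Loss, Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$, Geom. Funct. Anal. 2 (1992), 90--104.

\bibitem{CLW} H. Chen, J.-M. Li and K. Wang, Blow up analysis for Keller-Segel system, arXiv:2210.12299.

\bibitem{CGMN1} C. Collot, T.-E. Ghoul, N. Masmoudi and V. T. Nguyen, Refined description and stability for singular solutions of the 2D Keller-Segel system, Comm. Pure Appl. Math. 75 (2022), 1419--1516.

\bibitem{CGMN2} C. Collot, T.-E. Ghoul, N. Masmoudi and V. T. Nguyen, Singularity formed by the collision of two collapsing solitons in interaction for the 2D Keller-Segel system, arXiv:2409.05363.

\bibitem{DD} M. del Pino and J. Dolbeault, Best constants for Gagliardo-Nirenberg inequalities and applications to nonlinear diffusions, J. Math. Pures Appl. 81 (2002), 847--875.

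\bibitem{Li} Y. Y. Li, Harnack type inequality: the method of moving planes, Comm. Math. Phys. 200 (1999), 421--444.

\bibitem{LS} Y. Y. Li and I. Shafrir, Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two, Indiana Univ. Math. J. 43 (1994), 1255--1270.

\bibitem{Lieberman} G. M. Lieberman, Second Order Parabolic Differential Equations, World Scientific, 1996.

\bibitem{Miz} N. Mizoguchi, Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system, Comm. Pure Appl. Math. 75 (2022), 1870--1886.

\bibitem{OSS} H. Ohtsuka, T. Senba and T. Suzuki, Blowup in infinite time in the simplified system of chemotaxis, Adv. Math. Sci. Appl. 17 (2007), 445--472.

\bibitem{Suzuki} T. Suzuki, Free Energy and Self-Interacting Particles, Birkh\"auser, 2005.

\bibitem{WS} W. H. Wong and X. Shen, Probability inequalities for likelihood ratios and convergence rates of sieve MLEs, Ann. Statist. 23 (1995), 339--362.

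\end{thebibliography}
\end{document}
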